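\documentclass[english]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{babel}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{ex*}{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
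\newcommand{\dia}[1]{\langle #1\rangle}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\title{Comparison of integral structures in weight one:\\ a $p$-adic class number formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In weight one, the reductions of classical modular forms account for only part of Katz's geometric modular forms. The discrepancy is a finite group, the torsion in $H^1(\fX,\omega)$, which involves sporadic primes not dividing the level. We show that its order is a special value of the characteristic series of $U_p$. For modular curves of squarefree level, and two characters carrying no classical forms of the relevant kind, the quotient of the two Fredholm determinants $\det(1-p\dia{p}^{-1}U_p^2)$ on overconvergent forms of weight one is an algebraic number. Away from the level, it generates the quotient of the Fitting ideals of the $p$-new torsion. For Shimura curves over $\Q$ we prove such a formula with no hypothesis on classical forms and for non-abelian level structures. There the analytic side is the central value of a $p$-adic Selberg zeta function, and all primes $p$ dividing the discriminant give the same algebraic number.
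\end{abstract}

\tableofcontents

\section{Introduction}

Let $k\geq1$ and $N\geq5$ be integers, let $\fX_1(N)$ be the modular curve over $\Z[1/N]$, and let $\omega$ be its modular sheaf. There are two ways to define a modular form of weight $k$ modulo an integer $n$ prime to $N$. One can reduce a classical form with integral $q$-expansion, or one can follow Katz and take a section of $\omega^{\otimes k}$ over $\Z/n\Z$. The first module lies in the second, and the quotient is the $n$-torsion of $H^1(\fX_1(N),\omega^{\otimes k})$. It vanishes for $k\geq2$ \cite[\S1.7]{Kat73}. For $k=1$ the torsion of $H^1$ is often non-zero, and the purpose of this paper is to find a formula for its order.

We first recall what is known. In weight $k\geq2$, the comparison between $q$-expansions and geometry is a problem at the primes dividing the level. Deligne and Rapoport \cite[VII]{DR73} and Conrad \cite{Con17} bounded the resulting denominators by intersection theory, \v{C}esnavi\v{c}ius, Neururer and Saha \cite{CNS} treated newforms, and Kling \cite{Kli23} found the exact exponent at full level. These answers depend only on the weight and the level.

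The comparison made by Edixhoven in \cite{Edi06} was aimed at weight one, where the primes that occur follow no visible pattern. An appendix to that paper gives Mestre's non-liftable form modulo $2$ of level $1429$. Buzzard \cite{Buz14} found one modulo $199$ of level $82$, and Schaeffer \cite{Sch15} found many more. An eigenform of weight one modulo $\ell$ has a Galois representation unramified at $\ell$ \cite{Edi92,Wie14}, and under suitable hypotheses the Hecke algebra of $H^1$ is the corresponding deformation ring \cite{CG18}. So the torsion of $H^1$ is a non-abelian analogue of a class group, and we are asking for its class number formula.

At the archimedean place there is a model for such a formula. The determinant of the Laplacian in weight one is the value at $s=1/2$ of a Selberg zeta function \cite{Sar87}, and it varies with the character like the absolute square of a theta constant \cite{Fay92}. Freixas \cite{Fre09} relates Selberg zeta values to integral structures by arithmetic Riemann--Roch, and Calegari and Venkatesh \cite{CV19} study torsion on arithmetic $3$-manifolds in the same spirit. In another direction, Chinburg, Pappas and Taylor \cite{CPT09} use cubic structures to compute the ideal classes of lattices of forms of weight two.

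Our formula is $p$-adic. Its analytic side is the characteristic series of $U_p$ on overconvergent forms \cite{Kat73,Col97}, which is usually studied through its zeros. In weight $k\geq2$, the determinant $\det(1-p^{2-k}\dia{p}^{-1}U_p^2)$ vanishes as soon as there is a $p$-new form of level $\Gamma_1(N)\cap\Gamma_0(p)$. In weight one there is no such form, and the determinant is a $p$-adic unit, given by an infinite product. We show that it measures the $p$-new \emph{torsion}. We know of no earlier result linking a value of this series to the order of a global group.

Let $N\geq5$ be squarefree. Let $H\subset(\Z/N\Z)^\times$ be a subgroup which contains $-1$ and no root of $x^2+1$ or $x^2+x+1$. Let $p\nmid N$ be any prime, and put
\[
\fX=\fX_1(N)/H,\qquad \fY=\fX(\Gamma_1(N)\cap\Gamma_0(p))/H
\]
over $\Z[1/Np]$. Fix a prime $q\mid N$. On either curve, let $\fc$ be the reduced divisor of those cusps at which the $q$-part of the level point lies in the identity component. These are half of the cusps. For an odd character $\chi$ of $H$, let $\omega_\chi$ be the sheaf of forms of weight one on which $H$ acts by $\chi$. The two quantities to be compared are
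\[
I^{\rm new}(\chi)=\frac{\Fitt H^1(\fY,\omega_\chi(-\fc))}{\bigl(\Fitt H^1(\fX,\omega_\chi(-\fc))\bigr)^2}
\qquad\text{and}\qquad
L_p(\chi)=\det\bigl(1-p\dia{p}^{-1}U_p^2\bigr),
\]
where the Fredholm determinant is taken on the overconvergent sections of $\omega_\chi(-\fc)$. The comparison rests on two computations.

\begin{itemize}
\item We compute how the Fitting ideal of $H^1$ changes under a twist by a line bundle of finite order. The change is generated by a value $\theta$ of an algebraic function on the Jacobian.
\item We compute $\theta$ in $\Cp$ by cutting the curve along circles in the supersingular annuli. The determinant which governs the gluing turns out to be $L_p(\chi)$.
\end{itemize}

\begin{thm}\label{main modular}
Let $\chi_1,\chi_2$ be odd characters of $H$, and suppose that no non-zero classical form of weight one on $\Gamma_1(N)$ with character $\chi_1$ or $\chi_2$ vanishes along $\fc$. Then $L_p(\chi_1)/L_p(\chi_2)$ is an algebraic number, and
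\[
\left(\frac{L_p(\chi_1)}{L_p(\chi_2)}\right)=\frac{I^{\rm new}(\chi_1)}{I^{\rm new}(\chi_2)}
\]
as fractional ideals of $\overline{\Z}[1/Np]$.
\end{thm}

When $N$ is prime, the hypothesis says only that there is no cusp form of weight one with either character.

On a Shimura curve no such hypothesis is needed. Let $D>1$ be the discriminant of an indefinite quaternion algebra over $\Q$. Let $N$ now be any integer prime to $D$ modulo which $x^2+1$ and $x^2+x+1$ have no roots. For an odd Dirichlet character $\chi$ modulo $N$, let $I(\chi)$ be the Fitting ideal of the finite module $H^1(\fX_0^D(N),\omega_\chi)$. For $p\mid D$ put
\begin{equation}\label{Hecke limit}
Z_p(\chi)=\lim_{j\to\infty}\det\Bigl(1-p\chi(p)^{-1}T_p^2\Bigm| S_{1+(p-1)p^j}\bigl(\Gamma_0(ND/p),\chi\bigr)^{D/p\text{-new}}\Bigr).
\end{equation}
We will see that this $p$-adic limit exists, and that it is the central value of a Selberg zeta function with values in $\Cp$.

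\begin{thm}\label{main Shimura}
Let $\chi_1,\chi_2$ be odd Dirichlet characters modulo $N$, and let $m$ be the order of $\chi_1/\chi_2$. There is an element $\Phi$ of $\Q(\chi_1,\chi_2)$ such that
\[
\Phi=\left(\frac{Z_p(\chi_1)}{Z_p(\chi_2)}\right)^{m^2}
\]
for every prime $p\mid D$ and every embedding $\Q(\chi_1,\chi_2)\to\Cp$. It satisfies $\Phi\equiv1\pmod D$, and it generates the fractional ideal $(I(\chi_1)/I(\chi_2))^{m^2}$ of $\overline{\Z}[1/ND]$.
\end{thm}

Thus limits taken in different completions, and formed from different spaces of modular forms, give a single algebraic number. Theorem \ref{general Shimura} extends this from $\chi_1-\chi_2$ to virtual representations of dimension zero, so it also compares the torsion at different levels. All of our formulas concern quotients. We do not evaluate a single $L_p(\chi)$ or $Z_p(\chi)$ (see Remark \ref{constant}), and we do not determine the valuations at primes dividing $N$.

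The principle that a gluing determinant is a theta function is familiar over $\mathbb C$, for instance from Segal and Wilson \cite{SW85}. Products over Schottky groups like ours occur in the work of Zograf and of McIntyre and Takhtajan \cite{MT06}, and Ichikawa \cite{Ich14} proved rationality results, up to periods, for complex Ruelle zeta values at integers $\geq2$. The non-archimedean counterpart of the Selberg zeta function considered in \cite{Iha66,LMPT} is a rational function which records only the lengths of closed geodesics. Ours records the eigenvalues themselves.

The paper is organized as follows. Section \ref{sec:ideal} constructs $\theta$ and determines its ideal. Section \ref{sec:modular} computes it on modular curves and proves Theorem \ref{main modular}. Section \ref{sec:Mumford} computes it on Mumford curves, and Section \ref{sec:Shimura} deduces the results on Shimura curves. The facts we need about Fredholm determinants are collected in Appendix \ref{apx}.

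\subsection{Notation}

A \emph{number ring} is a ring $\OO=\OO_K[1/n]$, where $K\subset\overline{\Q}$ is a number field. The Fitting ideal of a finite $\OO$-module $T$ is $\Fitt T=\prod_{\mathfrak l}\mathfrak l^{\,{\rm length}(T_{\mathfrak l})}$. We extend ideals to $\overline{\Z}[1/n]$, so that $K$ may be enlarged at will. We write $a\doteq b$ if $a/b$ is a root of unity. In Theorem \ref{main modular} and Section \ref{sec:modular}, an embedding $\overline{\Q}\to\Cp$ is fixed.

A vector bundle on a projective curve over a field is \emph{acyclic} if $H^0=H^1=0$. Jacobians are written multiplicatively, tensor signs between line bundles are omitted, and $t_x$ is translation by $x$. We identify a projective curve over $\Cp$ with its analytification.

\section{The torsion ideal}\label{sec:ideal}

\subsection{Formulation}

Let $\fX$ be a smooth projective curve over a number ring $\OO$, and let $M$ be a vector bundle on $\fX$ which is acyclic on the generic fiber. Then $H^0(\fX,M)=0$, and
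\[
H^1(\fX,M)\simeq H^0(\fX,M\otimes K/\OO)
\]
is finite. It is the module of all sections of $M$ with torsion coefficients.

\begin{defn}
The \textbf{torsion ideal} of $M$ is $I(M)=\Fitt H^1(\fX,M)$.
\end{defn}

\subsection{Geometric interpretation}

Let $X$ be a connected smooth projective curve over an algebraically closed field of characteristic zero, let $J$ be its Jacobian, and let $M$ be an acyclic line bundle on $X$. As $x$ varies in $J$, the cohomology of $Mx$ is computed locally on $J$ by a square matrix, compatibly with base change. The determinants of these matrices define an effective divisor $\Theta$ on $J$. Its support is the set of $x$ for which $Mx$ is not acyclic.

Let $\xi$ be a line bundle with $\xi^m\simeq\OO_X$. By the theorem of the square, there is a rational function $F$ on $J$ with
\[
{\rm div}(F)=m\,(t_\xi^*\Theta-\Theta).
\]
The product of its translates by the powers of $\xi$ has trivial divisor. We scale $F$ so that
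\begin{equation}\label{norm one}
\prod_{j=0}^{m-1}F(x\xi^j)=1 .
\end{equation}
This determines $F$ up to an $m$th root of unity, so $\Phi=F^m$ is canonical.

\begin{defn}
If $M\xi$ is also acyclic, we let $\theta(M,\xi)$ denote any $m$th root of $F(1)$. Thus $\theta(M,\xi)^{m^2}=\Phi(1)$.
\end{defn}

The construction commutes with embeddings of the base field.

\begin{prop}\label{theta ideal}
Let $\fX$ be a smooth projective curve over a number ring $\OO$, with geometrically connected fibers. Let $M$ and $\xi$ be line bundles on $\fX$ such that $\xi^m\simeq\OO_{\fX}$, and such that $M$ and $M\xi$ are acyclic on the generic fiber. Then $\theta(M,\xi)$ generates $I(M\xi)/I(M)$.
\end{prop}

\begin{proof}
Enlarge $K$ so that $\fX$ has a section and $F$ is defined over $K$. The same local determinants define a Cartier divisor $\Theta$ on the abelian scheme $\mathcal J=\Pic^0_{\fX/\OO}$. Its pullbacks along the sections $1$ and $\xi$ are $I(M)$ and $I(M\xi)$.

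The divisor ${\rm div}(F)-m(t_\xi^*\Theta-\Theta)$ on $\mathcal J$ is vertical. The fibers of $\mathcal J$ are integral, so it is the pullback of a divisor $\mathfrak a$ on ${\rm Spec}(\OO)$. Adding its translates by the powers of $\xi$ and using (\ref{norm one}), we get $m\mathfrak a=0$, hence $\mathfrak a=0$. Pulling back along the identity section now shows that $F(1)$ generates $(I(M\xi)/I(M))^m$.
\end{proof}

\subsection{\label{sub:modification}Modification along a divisor}

We return to an algebraically closed base field. Let $R=R_+-R_-$ be a divisor on $X$, where $R_+$ and $R_-$ are effective of the same degree $n$ and have disjoint supports. For a line bundle $L$, put $L_\pm=H^0(R_\pm,L(R_+)|_{R_\pm})$, and let
\[
a:H^0(X,L(R_+))\to L_+,\qquad b:H^0(X,L(R_+))\to L_-
\]
be the restriction maps. If $L$ is acyclic then $a$ is an isomorphism, and if $L(R)$ is acyclic then so is $b$. When both hold we set
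\[
S_X(L)=ba^{-1}:L_+\to L_- .
\]

Fix an isomorphism $\xi^m\simeq\OO_X$. At each point of $R$, choose a generator of the completed stalk of $\xi$ whose $m$th power is $1$. This identifies $(L\xi)_\pm$ with $L_\pm$. If $L$, $L\xi$, $L(R)$ and $L\xi(R)$ are acyclic, we obtain a number
\[
\sigma_X(L)=\det\bigl(S_X(L\xi)\,S_X(L)^{-1}\bigr),
\]
whose $m$th power does not depend on the generators.

\begin{lem}\label{sigma}
If $L=Mx$ with $x\in J$, then $\sigma_X(L)^{m^2}=\Phi(x(R))/\Phi(x)$.
\end{lem}

\begin{proof}
Let $x$ vary. Locally on $J$, the cohomology of $L(R_+)$ is computed by a matrix $d$ with $r$ rows and $r+n$ columns, and $a$ and $b$ are represented by matrices with $n$ rows. Stacking them gives square matrices $(d;a)$ and $(d;b)$, which compute the cohomology of $L$ and $L(R)$. We have $\det S_X(L)=\det(d;b)/\det(d;a)$. Hence $\sigma_X(Mx)^m$ is a rational function of $x$ with divisor
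\[
m\,\bigl(t_{\xi(R)}^*\Theta-t_\xi^*\Theta-t_{\OO(R)}^*\Theta+\Theta\bigr).
\]
This is also the divisor of $F(x(R))/F(x)$, so the two functions differ by a constant $c$. For each of them, the product of the translates by $1,\xi,\dots,\xi^{m-1}$ equals $1$: the first product telescopes, and the second is given by (\ref{norm one}). Therefore $c^m=1$.
\end{proof}

\section{Computing the determinant on modular curves}\label{sec:modular}

In this section $N$, $H$, $p$, $q$, $\fX$, $\fY$ and $\fc$ are as in Theorem \ref{main modular}. We write $X$ and $Y$ for the fibers of $\fX$ and $\fY$ over $\Cp$.

\subsection{Decomposing the curve}

Points of $\fX_1(N)$ are pairs $(E,Q)$, and the diamond operators act on forms by $(\dia{h}f)(E,Q)=f(E,hQ)$.

\begin{lem}\label{degree}
The group $H/\{\pm1\}$ acts freely on $\fX_1(N)$ over $\Z[1/N]$. For $\chi$ odd, $\omega_\chi(-\fc)$ is a line bundle of Euler characteristic zero on both $\fX$ and $\fY$.
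\end{lem}

\begin{proof}
Suppose that an automorphism of $E$ sends $Q$ to $hQ$, with $h\in H$. If $E$ is smooth and the automorphism is not $\pm1$, then $h$ or $-h$ is a root of $x^2+1$ or $x^2+x+1$, which is excluded. Suppose that $E$ is an $n$-gon. Up to sign, its automorphisms act trivially on the identity component and on the component group. Since $N$ is squarefree, this forces $h=\pm1$.

The element $-1$ acts on $\omega$ by $-1$, so $\omega_\chi$ is a line bundle by \'etale descent. By the Kodaira--Spencer isomorphism \cite[10.13.11]{KM85}, its degree is $g-1+c/2$, where $g$ is the genus and $c$ the number of cusps. For each $n\mid N$ there are $\varphi(N)/2$ cusps of $\fX_1(N)$ given by an $n$-gon, and $\fc$ comes from those with $q\nmid n$. Two cusps of $\fY$ lie over each cusp of $\fX$. Thus $\deg\fc=c/2$ on both curves.
\end{proof}

Let $(E,Q,C)$ be a point of $Y$ and let $\phi:E\to E/C$ be the quotient map. We have the two degeneracy maps and the Atkin--Lehner automorphism
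\[
\pi_1(E,Q,C)=(E,Q),\qquad \pi_2(E,Q,C)=(E/C,\phi Q),\qquad w(E,Q,C)=(E/C,\phi Q,E[p]/C).
\]
On sections of $\omega_\chi(-\fc)$ we put $wf=\phi^*(f\circ w)$, so that $w^2=p\dia{p}$.

Let $v(E)\in[0,1]$ be the truncated valuation of the Hasse invariant. Let $\cW\subset Y$ be the affinoid on which $v(E)\leq1/2$ and $C$ is the canonical subgroup, and put $\cW'=w\cW$. Let $\cV\subset X$ be the affinoid $v\geq1/2$; it consists of one closed disc for each supersingular point. We use the following consequences of the theory of the canonical subgroup, which hold for every $p$ (\cite[3.10.7]{Kat73}, \cite[Theorem 3.3]{Buz03}).

\begin{itemize}
\item The canonical subgroup gives a section of $\pi_1$ over the region $v<p/(p+1)$. In particular, $\pi_1$ identifies $\cW$ with the connected affinoid $v\leq1/2$ of $X$.
\item We have $Y=\cW\cup\cW'$. The intersection $\cC=\cW\cap\cW'$ is the union of the circles $v=1/2$ in $\cW$.
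\item We have $\pi_1^{-1}(\cV)\subset\cW'$. If $v(E)\leq 1/2$ and $C$ is not canonical, then $(E,Q,C)\in\cW'$.
\end{itemize}

Let $X'$ be a second copy of $X$, with discs $\cV'$, and embed $\cW'$ in $X'$ by $\pi_2$. We obtain three curves
\[
X=\cW\cup\cV,\qquad X'=\cW'\cup\cV',\qquad Y=\cW\cup\cW',
\]
each glued from two affinoids along $\cC$. Fix $\chi$ and write $M$ for $\omega_\chi(-\fc)$ on each of them. These three sheaves are identified over $\cW$ by $\pi_1^*$ and over $\cW'$ by $\phi^*\pi_2^*$.

Let $\cH=H^0(\cC,M)$. Restriction embeds the sections of $M$ over $\cW,\cW',\cV,\cV'$ as subspaces $W,W',V,V'$ of $\cH$. By \v{C}ech cohomology, $M$ is acyclic on $X$ if and only if $\cH=W\oplus V$. The sum is then topological, by the open mapping theorem. The same holds for $X'$ and $Y$.

\subsection{The gluing determinant}

We will need to vary the line bundle.

\begin{defn}
A \textbf{twist} is a quadruple $x=(x_1,e_1,x_2,e_2)$. Here $x_1$ and $x_2$ are line bundles of degree zero on $X$ and $X'$, and $e_i$ is a generator of $x_i$ over the region $v\geq r$, for some $r<1/2$. A twist is \textbf{one-sided} if one of the pairs $(x_i,e_i)$ is $(\OO,1)$.
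\end{defn}

Twists form a group under tensor product. A twist $x$ gives a line bundle $x_Y$ on $Y$, obtained by gluing $x_1|_{\cW}$ to $x_2|_{\cW'}$ so that $e_1=e_2$ on $\cC$. We will see in Lemma \ref{approximation} that $x_Y$ has degree zero.

The generators $e_i$ identify the sections of the twisted bundles over $\cC$, $\cV$ and $\cV'$ with $\cH$, $V$ and $V'$. The sections over $\cW$ and $\cW'$ become new subspaces $W_x$ and $W'_x$ of $\cH$. Suppose that $Mx_1$ and $Mx_2$ are acyclic. Let
\[
\alpha:W'_x\to W_x,\qquad\beta:W_x\to W'_x
\]
be the projections along $V$ and along $V'$, respectively.

\begin{lem}
The map $\alpha$ is compact.
\end{lem}

\begin{proof}
It suffices to show that $W'_x\to\cH/V$ is compact. Write each disc of $\cV$ as $|z|\leq1$ and choose a generator of $M$ on it. Then $\cH/V$ is a sum of spaces of Laurent tails $\sum_{n>0}c_nz^{-n}$. For $\rho<1$ close to $1$, the canonical subgroup lifts the annulus $\rho\leq|z|\leq1$ to a part of $\cW'$ on which $e_2$ is defined. Hence the tail of $f\in W'_x$ satisfies $|c_n|\leq c\rho^n\|f\|$, with $c$ independent of $f$ and $n$.
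\end{proof}

\begin{defn}
The \textbf{gluing determinant} of $x$ is $\Delta(x)=\det(T_x)$, where $T_x=1-\alpha\beta$. We call $x$ \textbf{admissible} if $Mx_1$, $Mx_2$ and $Mx_Y$ are all acyclic.
\end{defn}

The operator $T_x$ is the composite of the projections
\begin{equation}\label{Tx}
W_x\xrightarrow{\ \text{along }W'_x\ }V'\xrightarrow{\ \text{along }V\ }W_x .
\end{equation}
If $x$ is admissible then both are isomorphisms, so $\Delta(x)\neq0$. Since $\det(1-\alpha\beta)=\det(1-\beta\alpha)$, the curves $X$ and $X'$ play symmetric roles in $\Delta$.

The next result brings in $U_p$. Its starting point is the classical trace relation of Atkin and Lehner.

\begin{prop}\label{Up}
Suppose that $M=\omega_\chi(-\fc)$ is acyclic on $X$. Then the trivial twist is admissible, and $\Delta(1)=L_p(\chi)$.
\end{prop}

\begin{proof}
The space $W$ consists of the $\frac12$-overconvergent sections of $M$, and $L_p(\chi)$ may be computed on it. For $f\in W$ and $(E,Q,C)\in\cW$, we have by definition
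\[
(U_pf)(E,Q,C)=\frac1p\sum_{C'\neq C}(wf)(E,Q,C').
\]
The form $wf$ is defined on $\cW'\supset\pi_1^{-1}(\cV)$, so its trace along $\pi_1$ is an element of $V$. On $\cC$ this trace equals $wf+pU_pf$. Therefore
\[
\alpha(wf)=-pU_pf .
\]
Since $w$ exchanges $W$ with $W'$ and $V$ with $V'$, we have $\beta=w\alpha w^{-1}$. Using $w^{-1}=w\circ(p\dia{p})^{-1}$, we find $\beta f=-wU_p\dia{p}^{-1}f$. Hence
\[
\alpha\beta=p\dia{p}^{-1}U_p^2 ,
\]
and $\Delta(1)=L_p(\chi)$.

The eigenvalues of $U_p$ are integral, because $U_p$ does not increase the norm of a $q$-expansion. So $T_1$ is injective. As $W\cap W'\subset\ker T_1$, we get $H^0(Y,M)=0$, and $M$ is acyclic on $Y$ by Lemma \ref{degree}.
\end{proof}

\subsection{Varying the twist}

Let $R$ be a divisor of degree zero supported in $\cW\setminus\cC$. It defines a one-sided twist $(\OO(R),1,\OO,1)$, and we write $x(R)$ for its product with $x$. We may regard $R$ as a divisor on $X$ or on $Y$. The maps $S_X(Mx_1)$ and $S_Y(Mx_Y)$ of \S\ref{sub:modification} then have the same source $L_+$ and the same target $L_-$.

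\begin{prop}\label{elementary}
If $x$ and $x(R)$ are admissible, then
\[
\frac{\Delta(x(R))}{\Delta(x)}=\det\bigl(S_Y(Mx_Y)\,S_X(Mx_1)^{-1}\bigr).
\]
\end{prop}

\begin{proof}
Let $u_X,u_Y:W_x\to W_{x(R)}$ be the projections along $V$ and along $W'_x$. Both are isomorphisms. By (\ref{Tx}) we have $T_{x(R)}=u_XT_xu_Y^{-1}$, which is conjugate to $u_Y^{-1}u_XT_x$. We must therefore compute $u_Y^{-1}u_X$.

Let $\widehat W\subset\cH$ be the space of sections of $Mx_1(R_+)$ over $\cW$. The restriction maps $a:\widehat W\to L_+$ and $b:\widehat W\to L_-$ have kernels $W_x$ and $W_{x(R)}$. Moreover
\[
\widehat W\cap V=H^0(X,Mx_1(R_+)),\qquad \widehat W\cap W'_x=H^0(Y,Mx_Y(R_+)).
\]
Let $s:L_-\to\widehat W\cap V$ be the inverse of $b$, and let $r:L_+\to\widehat W\cap W'_x$ be the inverse of $a$. Then $u_X=1-sb$ and $u_Y^{-1}=1-ra$. Since $a$ vanishes on $W_x$,
\[
u_Y^{-1}u_X=1-(1-ra)sb .
\]
This differs from the identity by a map which factors through $L_-$. Its determinant is therefore that of the endomorphism $1-b(1-ra)s=(br)(as)$ of $L_-$. Finally, $br=S_Y(Mx_Y)$ and $as=S_X(Mx_1)^{-1}$.
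\end{proof}

Twists by divisors approximate all one-sided twists.

\begin{lem}\label{approximation}
Let $y=(y_1,e_1,\OO,1)$ be a twist. There are divisors $R_n$ of degree zero, supported in $\cW\setminus\cC$, with the following properties.
\begin{enumerate}
\item[a.] On $X$ we have $\OO(R_n)\simeq y_1$. The bundle $y_Y$ has degree zero, and $\OO(R_n)\to y_Y$ in $\Pic^0(Y)(\Cp)$.
\item[b.] If $xy$ is admissible, then $x(R_n)$ is admissible for large $n$, and $\Delta(x(R_n))\to\Delta(xy)$.
\end{enumerate}
\end{lem}

\begin{proof}
The affinoid $\cV$ has the form $|f|\leq1$ for a rational function $f$ on $X$ \cite[Th\'eor\`eme 1]{FM86}. Hence the rational sections of $y_1$ without poles on $\cV$ are dense in $H^0(\cV,y_1)$. Choose such sections $s_n$ so that $g_n=s_n/e_1$ tends to $1$ in $\OO(\cV)$, with $|g_n-1|<|p|$. Put $R_n={\rm div}(s_n)$.

On $Y$, the bundles $\OO(R_n)$ and $y_Y$ differ by the line bundle with transition function $g_n$ on $\cC$. Gluing by $\exp(z\log g_n)$ defines an analytic homomorphism from the disc $|z|\leq1$ to $\Pic^0(Y)$. Its derivative is the class of $\log g_n$ in $H^1(Y,\OO)$, and this class tends to $0$. For large $n$ the homomorphism is therefore given by the exponential map of $\Pic^0(Y)$, and its value at $z=1$ tends to the identity. This proves (a).

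Acyclicity is an open condition, so $x(R_n)$ is admissible for large $n$. Multiplication by $s_n$ shows that $g_nW_{x(R_n)}=W_{xy}$, and we have $g_nV=V$. Let $P:\cH\to W_{xy}$ be the projection along $V$, and let $P':\cH\to V'$ be the projection along $W'_x$. By (\ref{Tx}),
\[
g_nT_{x(R_n)}g_n^{-1}=Pg_nP'g_n^{-1}\quad\text{on }W_{xy}.
\]
This tends to $PP'=T_{xy}$ in operator norm, so the Fredholm determinants converge.
\end{proof}

By symmetry, Proposition \ref{elementary} and Lemma \ref{approximation} also hold with $X'$ in place of $X$.

\subsection{The formula}

Let $\chi_1,\chi_2$ be as in Theorem \ref{main modular}, and take $M=\omega_{\chi_2}(-\fc)$. The character $\chi_1/\chi_2$ of $H/\{\pm1\}$, of order $m$ say, defines a line bundle $\xi_X$ on $\fX$ with $\xi_X^m=\OO_{\fX}$. On $\fY$ it defines $\xi_Y=\pi_1^*\xi_X=\pi_2^*\xi_X$. Tensoring $M$ with these bundles gives $\omega_{\chi_1}(-\fc)$.

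The cover $\fX_1(N)\to\fX_1(N)/H$ is \'etale over $\Z_p$, so it splits over each supersingular residue disc. Thus $\xi_X$ has a generator $e_1$ on the region $v>0$ with $e_1^m=1$. Choose $e_2$ on $X'$ in the same way. Each disc of $\cV'$ meets exactly one circle of $\cC$, so we can multiply $e_2$ by a root of unity on each disc to arrange that $e_1=e_2$ on $\cC$. We obtain a twist
\[
\xi=(\xi_X,e_1,\xi_X,e_2),
\]
which satisfies $\xi^m=1$ and whose bundle on $Y$ is $\xi_Y$. By Proposition \ref{Up}, applied to $\chi_2$ and to $\chi_1$, the twists $1$ and $\xi$ are admissible, and
\[
\Delta(1)=L_p(\chi_2),\qquad\Delta(\xi)=L_p(\chi_1).
\]

\begin{thm}\label{modular theta}
We have
\[
\frac{L_p(\chi_1)}{L_p(\chi_2)}\doteq\frac{\theta(M,\xi_Y)}{\theta(M,\xi_X)^2}.
\]
\end{thm}

\begin{proof}
Let $\Phi_X$ and $\Phi_Y$ be the functions attached in Section \ref{sec:ideal} to $(M,\xi_X)$ and $(M,\xi_Y)$. Call a twist $x$ \emph{good} if $x$ and $x\xi$ are admissible, and for such $x$ put
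\[
G(x)=\left(\frac{\Delta(x\xi)}{\Delta(x)}\right)^{m^2}\frac{\Phi_X(x_1)\,\Phi_X(x_2)}{\Phi_Y(x_Y)}.
\]
We have to show that $G(1)$ is a root of unity.

\textbf{Step 1}. Suppose that $x$ and $x(R)$ are good. Proposition \ref{elementary}, applied to $x$ and to $x\xi$, gives
\[
\frac{\Delta(x\xi(R))\,\Delta(x)}{\Delta(x(R))\,\Delta(x\xi)}=\frac{\sigma_Y(Mx_Y)}{\sigma_X(Mx_1)},
\]
where the same local generators along $R$ are used on $X$ and on $Y$. By Lemma \ref{sigma}, $G(x(R))=G(x)$. The same holds for divisors in $\cW'\setminus\cC$.

\textbf{Step 2}. Suppose that $y$ is one-sided and that $x$ and $xy$ are good. Apply Lemma \ref{approximation} to $x$ and to $x\xi$. It shows that $x(R_n)$ is good for large $n$ and that $G(x(R_n))\to G(xy)$. By Step 1, $G(xy)=G(x)$.

\textbf{Step 3}. Write $\xi=\xi'\xi''$ as a product of one-sided twists for $X$ and $X'$. We claim that there are divisors $R$ in $\cW\setminus\cC$ and $R'$ in $\cW'\setminus\cC$ such that $1(R)$ is good and such that, with $x=1(R)(R')$, all the twists $x\xi'^i\xi''^j$ are admissible.

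To see this, let each of $R_+,R_-,R'_+,R'_-$ be a sum of $n$ variable points of $Y$, where $n$ is at least the genus of $Y$. The twists $1(R)$ and $\xi(R)$ are acyclic on $X'$ by hypothesis. Each of the finitely many other conditions asks that a point of one of the three Jacobians avoid a translate of $\Theta$, and this point is given by a surjective morphism from $Y^{4n}$. So the conditions hold on a dense Zariski open subset of $Y^{4n}$. This subset meets $(\cW\setminus\cC)^{2n}\times(\cW'\setminus\cC)^{2n}$, which proves the claim.

All the twists $x\xi'^i\xi''^j$ are now good. Applying Step 2 repeatedly, we find $G(x\xi^j)=G(x)=G(1(R))=G(1)$ for every $j$. On the other hand, $\xi^m=1$ and (\ref{norm one}) give $\prod_{j=0}^{m-1}G(x\xi^j)=1$. Hence $G(1)^m=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main modular}]
The curves and line bundles in Theorem \ref{modular theta} are defined over a number ring $\OO_K[1/Np]$, over which the curves are smooth. So the right side of that theorem is algebraic, and Proposition \ref{theta ideal} gives its ideal.
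\end{proof}

\begin{ex*}
One factor of the formula can be seen by hand. Let $N\equiv11\pmod{12}$ be prime, let $H=(\Z/N\Z)^\times$, and let $f$ be the Eisenstein series of weight one and character $\chi$, with constant term $a_0$. The form $f(\tau)-f(p\tau)$ vanishes at $\infty$ and has $U_p$-eigenvalue $\chi(p)$, so it contributes $1-p\chi(p)$ to $L_p(\chi)$. On the other side, the constant terms of $f$ and $wf$ at the two points of $\fc\subset Y$ form a matrix of determinant $\pm a_0^2(1-p\chi(p))$. Dividing by the square of the constant term on $X$ leaves the same factor.
\end{ex*}

\section{Computing the zeta function of a Mumford curve}\label{sec:Mumford}

\subsection{The zeta function}

Let $\Omega=\PP(\Cp)\setminus\PP(\Q_p)$. Let $\Gamma\subset\SL_2(\Q_p)$ be a discrete, cocompact, free subgroup, and let $X=\Gamma\backslash\Omega$. Each $\gamma\neq1$ in $\Gamma$ has a unique eigenvalue $\lambda_\gamma$ in $p\Z_p$. We have $\lambda_\gamma\to0$ as $\gamma$ runs through the conjugacy classes.

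Let $\kappa=\OO(-1)$, with its natural action of $\SL_2$. A point $\chi$ of the analytic torus $T={\rm Hom}(\Gamma,\mathbb G_m)$ gives line bundles $\xi_\chi$ and $\kappa_\chi=\kappa\xi_\chi$ on $X$, obtained by multiplying the action of $\Gamma$ on $\OO$ and on $\kappa$ by $\chi$. The map $\chi\mapsto\xi_\chi$ is an analytic homomorphism from $T$ to the Jacobian of $X$ \cite[VI]{GvdP80}.

\begin{defn}
For $\chi$ of finite order, the \textbf{central value of the $p$-adic Selberg zeta function} is
\begin{equation}\label{Euler}
Z(\chi)=\prod_{[\gamma]}\prod_{n\geq0}\bigl(1-\chi(\gamma)\lambda_\gamma^{2n+1}\bigr),
\end{equation}
where $[\gamma]$ runs through the non-trivial primitive conjugacy classes of $\Gamma$.
\end{defn}

This is Selberg's product at $s=1/2$, with $\lambda_\gamma^{-2}$ as the norm of $\gamma$. It converges, and $Z(\chi)\equiv1\pmod p$.

\subsection{A transfer operator}

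\begin{prop}\label{transfer}
There is an analytic function $Z$ on $T$ which is given by (\ref{Euler}) at points of finite order, and which generates the Fitting ideal of $H^1(X\times S,\kappa_\chi)$ over every affinoid open $S\subset T$. In particular, $\kappa_\chi$ is acyclic when $\chi$ has finite order.
\end{prop}

\begin{proof}
We use a good fundamental domain \cite[I.4]{GvdP80}. There are free generators $\gamma_1,\dots,\gamma_g$ of $\Gamma$, and open discs $B_a$ indexed by $a\in\Sigma=\{\gamma_1^{\pm1},\dots,\gamma_g^{\pm1}\}$, with the following properties. The corresponding closed discs $B_a^+$ are disjoint, and
\[
a(\PP\setminus B_{a^{-1}})=B_a^+,\qquad a(\PP\setminus B^+_{a^{-1}})=B_a .
\]
The translates of $\cF=\PP\setminus\bigcup B_a$ cover $\Omega$. For $\gamma\neq1$, the intersection $\cF\cap\gamma\cF$ is the circle $C_\gamma=B_\gamma^+\setminus B_\gamma$ if $\gamma\in\Sigma$, and is empty otherwise.

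Let $j:\cF\to X$ and $i:\coprod_k C_{\gamma_k}\to X$ be the natural maps. An affinoid in $\Omega$ is covered by finitely many translates of $\cF$, no three of which meet. Tate's acyclicity theorem therefore gives an exact sequence $0\to\kappa_\chi\to j_*j^*\kappa_\chi\to i_*i^*\kappa_\chi\to0$ on $X\times S$. Hence the cohomology of $\kappa_\chi$ is computed by
\begin{equation}\label{Cech}
H^0(\cF\times S,\kappa)\longrightarrow\bigoplus_{k=1}^gH^0(C_{\gamma_k}\times S,\kappa),\qquad f\longmapsto\bigl(f-\chi(\gamma_k)\gamma_kf\bigr)_k .
\end{equation}

Put $V_a=H^0((\PP\setminus B_a)\times S,\kappa)$. Since $\kappa$ is acyclic on $\PP$, we have Mittag-Leffler decompositions
\[
H^0(\cF\times S,\kappa)=\bigoplus_{a\in\Sigma}V_a,\qquad H^0(C_a\times S,\kappa)=V_a\oplus aV_{a^{-1}} .
\]
Define an operator $\cL$ on $\bigoplus V_a$ by
\[
(\cL f)_a=\chi(a)\sum_{b\neq a^{-1}}af_b .
\]
It is compact, because $B^+_{a^{-1}}$ lies in the open disc $\PP\setminus B_b^+$ when $b\neq a^{-1}$. The two components of $f-\chi(a)af$ on $C_a$ are
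\[
((1-\cL)f)_a\in V_a\qquad\text{and}\qquad-\chi(a)\,a\,((1-\cL)f)_{a^{-1}}\in aV_{a^{-1}} .
\]
So the map (\ref{Cech}) is $1-\cL$ followed by an isomorphism. We define $Z=\det(1-\cL)$. This is compatible with shrinking $S$, and it generates the Fitting ideal by Lemma \ref{Fitting}.

It remains to compute $Z$. The trace of $\cL^n$ is the sum of $\chi(\gamma)\Tr(\gamma\mid V_{a_1})$ over the cyclically reduced words $\gamma=a_1\cdots a_n$. For such a word, $\gamma^{-1}$ maps the disc $\PP\setminus B_{a_1}$ strictly into itself. At its fixed point in this disc, $\gamma$ acts by $\lambda_\gamma$ on the fiber of $\kappa$ and by $\lambda_\gamma^2$ on the cotangent space. In terms of Taylor expansions at that point, $\gamma$ is triangular on $V_{a_1}$ with diagonal entries $\lambda_\gamma,\lambda_\gamma^3,\lambda_\gamma^5,\dots$. Grouping the words into conjugacy classes gives
\[
\det(1-u\cL)=\prod_{[\gamma]}\prod_{n\geq0}\bigl(1-\chi(\gamma)\lambda_\gamma^{2n+1}u^{|\gamma|}\bigr),
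\]
where $|\gamma|$ is the cyclically reduced length. If $\chi$ has finite order, the product converges uniformly on $|u|\leq1$, and we may put $u=1$.
\end{proof}

\subsection{The central value}

\begin{thm}\label{Mumford theta}
Let $\chi_1,\chi_2$ be characters of $\Gamma$ of finite order, and let $\psi=\chi_1/\chi_2$ satisfy $\psi^m=1$. Then
\[
\left(\frac{Z(\chi_1)}{Z(\chi_2)}\right)^{m^2}=\theta(\kappa_{\chi_2},\xi_\psi)^{m^2}.
\]
\end{thm}

\begin{proof}
Let $\Theta$ and $F$ be attached to $(\kappa_{\chi_2},\xi_\psi)$. By Proposition \ref{transfer}, the pullback of $\Theta$ to $T$ is the divisor of $\chi\mapsto Z(\chi_2\chi)$. Hence
\[
\chi\longmapsto F(\xi_\chi)\left(\frac{Z(\chi_2\chi)}{Z(\chi_1\chi)}\right)^m
\]
is an invertible analytic function on $T$. Such a function is a monomial $c\,\chi(\gamma)$, with $c\in\Cp^\times$ and $\gamma\in\Gamma^{\rm ab}$. By (\ref{norm one}), the product of its translates by $1,\psi,\dots,\psi^{m-1}$ is $1$. This forces $\gamma=1$ and $c^m=1$. Now take $\chi=1$.
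\end{proof}

\section{Shimura curves}\label{sec:Shimura}

\subsection{Forms of weight one}

Let $\OO_B$ be a maximal order in the indefinite quaternion algebra of discriminant $D>1$, and let $N\geq3$ be prime to $D$. Abelian surfaces with an action of $\OO_B$ and a full level $N$ structure are classified by a smooth projective curve $\fS(N)$ over $\Z[1/ND]$ \cite{Buz97}. The group $G=(\OO_B/N)^\times\simeq\GL_2(\Z/N\Z)$ acts on it on the right.

We work over a number ring $\OO=\OO_K[1/ND]$ which is so large that $\OO_B\otimes\OO\simeq M_2(\OO)$ and that the components of $\fS(N)$ are geometrically connected. The invariant differentials of the universal abelian surface then form a bundle $\omega\oplus\omega$, and the line bundle $\omega$ is the sheaf of forms of weight one.

\begin{defn}
A subgroup $H\subset G$ is \textbf{small} if it contains $-1$ and has no element of determinant $1$ and trace $0$, $1$ or $-1$. A representation $\tau$ of $H$ is \textbf{odd} if $\tau(-1)=-1$.
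\end{defn}

For example, the upper triangular subgroup is small when $x^2+1$ and $x^2+x+1$ have no roots modulo $N$. An $\OO_B$-linear automorphism of an abelian surface is either $\pm1$ or has reduced characteristic polynomial $x^2+1$ or $x^2\pm x+1$. So if $H$ is small, then $H/\{\pm1\}$ acts freely on $\fS(N)$. For an odd representation $\tau$ of $H$ on a projective $\OO$-module, $\omega\otimes\tau$ descends to a vector bundle $\omega_\tau$ on $\fS_H=\fS(N)/H$.

Let $p\mid D$. Let $\OO'$ be a maximal order in the definite quaternion algebra of discriminant $D/p$, and let $\Gamma^{(p)}$ be the group of elements of reduced norm one in $\OO'[1/p]$. It is discrete and cocompact in $\SL_2(\Q_p)$, and it maps onto $\SL_2(\Z/N\Z)$. We use the theorem of \v{C}erednik and Drinfeld in the following form.

\begin{thm}[\cite{Dri76}; {\cite[I.5, II.8, III.5]{BC91}}]\label{CD}
Over $\Cp$ there is a $G$-equivariant isomorphism $\fS(N)\simeq\Gamma^{(p)}\backslash(\Omega\times G)$, under which $\omega$ is the descent of $\kappa$.
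\end{thm}

Here the adelic quotient of \cite{BC91} has been simplified by strong approximation. For the last assertion, Drinfeld's isomorphism identifies the formal group of the universal abelian surface with the universal special formal module. On $\Omega$, each graded piece of the Lie algebra of that module is the tautological quotient $\OO(1)$ of $\OO^2$, equivariantly for $\SL_2(\Q_p)$.

Let $H$ be small. By Theorem \ref{CD}, the components of $\fS_H$ over $\Cp$ are the curves $\Gamma_g\backslash\Omega$, where
\[
g\in\SL_2(\Z/N\Z)\backslash G/H,\qquad\Gamma_g=\{\gamma\in\Gamma^{(p)}:g^{-1}\gamma g\in H\}.
\]
The group $\Gamma_g/\{\pm1\}$ is torsion-free, hence free. So $\Gamma_g$ is the product of $\{\pm1\}$ and a group as in Section \ref{sec:Mumford}. For an odd representation $\tau$ over $\Cp$ we set
\[
Z_p(\tau)=\prod_g\prod_{[\gamma]}\prod_{n\geq0}\det\bigl(1-\tau(g^{-1}\gamma g)\lambda_\gamma^{2n+1}\bigr),
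\]
where $[\gamma]$ runs through the non-trivial primitive classes of $\Gamma_g/\{\pm1\}$. The factors do not depend on the sign of $\gamma$, because $\tau$ is odd.

By Proposition \ref{transfer}, $\omega$ is acyclic on the generic fiber of $\fS(N)$ (compare \cite{GK05}). Hence so is every $\omega_\tau$, and we can define $I(\tau)=I(\omega_\tau)$.

\subsection{The formula}

\begin{lem}\label{Artin}
The ideal $I(\tau)$ depends only on $\tau\otimes K$. Both $I$ and $Z_p$ are multiplicative in direct sums, and both are invariant under induction from a subgroup $H'\subset H$ containing $-1$.
\end{lem}

\begin{proof}
For the first claim it suffices to compare lattices with $\mathfrak l\tau\subset\tau'\subset\tau$, where $\mathfrak l$ is a prime. The quotient $\omega_\tau/\omega_{\tau'}$ is a vector bundle on the fiber at $\mathfrak l$. On an \'etale cover it becomes a sum of copies of $\omega$, so its Euler characteristic is zero. The long exact sequence in cohomology gives $I(\tau')=I(\tau)$.

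Multiplicativity is clear. The direct image of $\omega_\tau$ under $\fS_{H'}\to\fS_H$ is $\omega_{\Ind\tau}$, so $I(\Ind\tau)=I(\tau)$. For $Z_p$ the argument is the one for Artin $L$-functions. The primitive classes for $H'$ above a primitive class $[\gamma]$ for $H$ correspond to the orbits of $\gamma$ on $H/H'$. An orbit of length $f$ gives a conjugate $\gamma'$ of $\gamma^f$, and
\[
\det\bigl(1-u\Ind\tau(\gamma)\bigr)=\prod_{\gamma'}\det\bigl(1-u^f\tau(\gamma')\bigr).
\]
Now take $u=\lambda_\gamma^{2n+1}$.
\end{proof}

Thus $I$ and $Z_p$ extend to integral linear combinations of odd representations.

\begin{thm}\label{general Shimura}
Let $H$ be small, and let $\tau$ be a virtual odd representation of $H$ over $\overline{\Q}$ of dimension zero. There is an algebraic number $\theta(\tau)$ with the following properties.
\begin{enumerate}
\item[a.] For every $p\mid D$ and every embedding $\iota:\overline{\Q}\to\Cp$, we have $\iota\theta(\tau)\doteq Z_p(\iota\tau)$.
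\item[b.] It generates the fractional ideal $I(\tau)$ of $\overline{\Z}[1/ND]$, and it is a unit at all primes dividing $D$.
\end{enumerate}
\end{thm}

\begin{proof}
By Artin's induction theorem, the trivial character of $H/\{\pm1\}$ is a rational combination of permutation characters of cyclic subgroups. The preimage $H'\subset H$ of a cyclic subgroup is abelian. Multiplying Artin's relation by $\tau$, we write $\tau$ as a rational combination of the $\Ind_{H'}^H(\tau|_{H'})$. Each $\tau|_{H'}$ has dimension zero, so it is a sum of differences of odd characters. By Lemma \ref{Artin}, and since we may extract roots, it is enough to treat the case $\tau=\chi_1-\chi_2$ of two odd characters.

In that case $\omega_{\chi_1}=\omega_{\chi_2}\xi$, where $\xi$ is the line bundle of finite order defined by $\chi_1/\chi_2$. Let $\theta(\tau)$ be the product of the numbers $\theta(\omega_{\chi_2},\xi)$ over the components of $\fS_H$. Its definition involves neither $p$ nor $\iota$. Theorems \ref{CD} and \ref{Mumford theta} give (a). Proposition \ref{theta ideal} gives the first part of (b), and the second part follows from (a), since $Z_p(\iota\tau)\equiv1\pmod p$.
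\end{proof}

\begin{rmk}\label{constant}
It follows that there is a constant $c\in\Cp^\times$, depending on $H$, $D$ and $\iota$, such that $c^{-\dim\tau}Z_p(\tau)$ is algebraic and generates $I(\tau)$ for \emph{every} odd $\tau$. We have not determined $c$.
\end{rmk}

\subsection{Relating the zeta function to Hecke operators}

Let $H$ be the upper triangular subgroup, assumed small, so that $\fS_H=\fX_0^D(N)$ is geometrically connected. We regard an odd Dirichlet character $\chi$ as a character of $H$ through the lower right entry. It remains to identify the number $Z_p(\chi)$ just defined with the limit (\ref{Hecke limit}).

\begin{prop}\label{congruence}
Let $j\geq1$ and $k=1+(p-1)p^j$. Then
\[
Z_p(\chi)\equiv\det\Bigl(1-p\chi(p)^{-1}T_p^2\Bigm|S_k\bigl(\Gamma_0(ND/p),\chi\bigr)^{D/p\text{\rm-new}}\Bigr)\pmod{p^{j+1}}.
\]
\end{prop}

\begin{proof}
Let $\Gamma=\Gamma_1/\{\pm1\}$, a free group of rank $g$ say. Since $k$ is odd, $\rho={\rm Sym}^{k-2}(\Cp^2)\otimes\chi$ is a representation of $\Gamma$. Let $A_0$ and $A_1$ be the spaces of $\Gamma$-equivariant $\rho$-valued functions on the even and on the odd vertices of the Bruhat--Tits tree. Let $\delta$ be the adjacency operator, which exchanges them.

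By strong approximation and the Jacquet--Langlands correspondence, each $A_i$ is isomorphic to the space of cusp forms in the statement. Under this isomorphism $\delta^2$ is $T_p^2$ divided by the central Hecke operator at $p$, that is,
\[
\delta^2=p^{2-k}\chi(p)^{-1}T_p^2 .
\]
(The eigenvalues of the right side are unchanged on passing to the dual forms, of character $\chi^{-1}$, so the choice of conventions does not matter.) Let $\ell(\gamma)$ be the translation length of $\gamma$ on the tree. Ihara's determinant formula \cite{Iha66,Bas92} reads
\[
\prod_{[\gamma]}\det\bigl(1-\rho(\gamma)u^{\ell(\gamma)}\bigr)
=(1-u^2)^{(g-1)(k-1)}\det\bigl((1+pu^2)^2-u^2\delta^2\bigm|A_0\bigr).
\]

Write $\ell(\gamma)=2r$, so that $\epsilon_\gamma=p^r/\lambda_\gamma$ lies in $\Z_p^\times$, and put $u^2=p^{k-2}t$. The factor of $\gamma$ on the left becomes
\[
\prod_{n=0}^{k-2}\bigl(1-\chi(\gamma)\epsilon_\gamma^{k-2}\lambda_\gamma^{2n}t^r\bigr).
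\]
Its coefficients are integral, so we may substitute $t=p$ in the identity. We obtain
\[
\prod_{[\gamma]}\prod_{n=0}^{k-2}\bigl(1-\chi(\gamma)\epsilon_\gamma^{k-1}\lambda_\gamma^{2n+1}\bigr)
=(1-p^{k-1})^{(g-1)(k-1)}\det\bigl((1+p^k)^2-p\chi(p)^{-1}T_p^2\bigr).
\]
We have $\epsilon_\gamma^{k-1}\equiv1\pmod{p^{j+1}}$ and $k-1\geq j+1$, and the eigenvalues of $T_p$ are integral. Reducing modulo $p^{j+1}$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main Shimura}]
By Proposition \ref{congruence}, the limit (\ref{Hecke limit}) exists and is the zeta value $Z_p(\chi)$. Let $\xi$ be the line bundle defined by $\chi_1/\chi_2$, and put $\Phi=\theta(\omega_{\chi_2},\xi)^{m^2}$. By Theorems \ref{CD} and \ref{Mumford theta},
\[
\iota\Phi=\left(\frac{Z_p(\iota\chi_1)}{Z_p(\iota\chi_2)}\right)^{m^2}
\]
for every $p\mid D$ and every $\iota:\overline{\Q}\to\Cp$. The right side depends only on the restriction of $\iota$ to $\Q(\chi_1,\chi_2)$, so $\Phi$ lies in that field. It is congruent to $1$ modulo $p$ for all such $p$ and $\iota$, so $\Phi\equiv1\pmod D$. The ideal of $\Phi$ is given by Proposition \ref{theta ideal}.
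\end{proof}

\appendix

\section{Appendix -- Fredholm determinants}\label{apx}

Let $A$ be an affinoid algebra over $\Cp$, and let $V$ be a Banach $A$-module which is orthonormalizable for some equivalent norm. When $A=\Cp$, this includes every Banach space of countable type. A compact operator $\cL$ on $V$ has a Fredholm determinant
\[
\det(1-u\cL)=\exp\Bigl(-\sum_{n\geq1}\Tr(\cL^n)\frac{u^n}{n}\Bigr),
\]
which is an entire function of $u$ and commutes with base change. We use the following properties, for which see \cite{Ser62}, \cite[\S A]{Col97} and \cite[\S2]{Buz07}.

\begin{itemize}
\item The determinant is multiplicative on operators of the form $1-\cL$, and $\det(1-\alpha\beta)=\det(1-\beta\alpha)$ if $\alpha$ is compact.
\item If compact operators $\cL_n$ tend to $\cL$ in operator norm, then $\det(1-\cL_n)\to\det(1-\cL)$.
\item If $A=\Cp$, then $\det(1-\cL)=\prod(1-\lambda)$, taken over the non-zero eigenvalues with multiplicity. It is non-zero exactly when $1-\cL$ is invertible.
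\end{itemize}

\begin{lem}\label{Fitting}
The cokernel of $1-\cL$ is finitely presented, and $\det(1-\cL)$ generates its Fitting ideal.
\end{lem}

\begin{proof}
Write $\cL=\cL_0+\cL_1$, where $\|\cL_1\|<1$ and the image of $\cL_0$ lies in a finite free direct summand $V_0$. Then
\[
1-\cL=\bigl(1-\cL_0(1-\cL_1)^{-1}\bigr)(1-\cL_1).
\]
The second factor is invertible and its determinant is a unit. The first factor preserves $V_0$ and is the identity on $V/V_0$. It therefore has the same cokernel and the same determinant as its restriction to $V_0$.
\end{proof}

\end{document}
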